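# Hilbert's fourteenth problem for group actions on affine four-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in characteristic zero, the kernel of every locally nilpotent derivation of a polynomial ring in four variables is finitely generated. More generally, the ring of invariants of a unipotent group acting on an affine space of any dimension is finitely generated if its transcendence degree is at most three. Both bounds are sharp.

## 1. Introduction

Let $k$ be a field of characteristic zero and $B=k[x_1,\dots,x_n]$. Hilbert's fourteenth problem asks whether $B\cap K$ is finitely generated for each field $k\subset K\subset \operatorname{Frac}B$. Rings of invariants are the main case.

**Known results.** Zariski [Za] proved that the answer is yes when $\operatorname{trdeg}K\le 2$. Nagata [Na] gave the first counterexample. Kuroda gave counterexamples with $n=3$ [Ku1], and counterexamples that are kernels of derivations with $n=4$ [Ku2]. Chen and Ikoma [CI] showed that $B\cap K$ is nevertheless always contained in a finitely generated algebra with the same fraction field.

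Actions of $\mathbb G_a$ on $\mathbb A^n$ correspond to locally nilpotent derivations of $B$. For $n\le3$ their invariant rings are finitely generated by Zariski's theorem. Roberts [Ro], Freudenburg [Fr1] and Daigle–Freudenburg [DF1] found counterexamples for $n=7$, $6$ and $5$. The case $n=4$ remained open; see [Fr2]. It was known for triangular derivations [DF2] and, more generally, for derivations that annihilate a variable (Bhatwadekar–Daigle [BD]).

For linear actions, Weitzenböck's theorem gives finite generation for $\mathbb G_a$; Bunnett [Bu] has extended it to all characteristics. The preprint [H14] gives a linear counterexample for $\mathbb G_a^2$, and proves finite generation for linear $\mathbb G_a^2$-actions in at most five variables.

**New results.**

**Theorem A.** *Let $G$ be a connected linear algebraic group over $k$ whose radical is unipotent, for example a unipotent group. Let $G$ act algebraically on $\mathbb A^n_k$. If $\operatorname{trdeg}_kB^G\le3$, then $B^G$ is finitely generated.*

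**Theorem B.** *The kernel of every locally nilpotent derivation of $k[x_1,x_2,x_3,x_4]$ is finitely generated. More generally, every algebraic action of any linear algebraic group on $\mathbb A^4_k$ has a finitely generated ring of invariants.*

**Corollary C.** *For every subgroup $G\subset \mathrm{GL}_5(k)$, the ring $k[x_1,\dots,x_5]^G$ is finitely generated.*

By [DF1], Theorem A fails in transcendence degree four and Theorem B fails on $\mathbb A^5$.

**Outline.** Put $A=B^G$. The third homology of the quotient is spanned by links of holomorphic surface germs (§2). Suppose that $A$ is obtained from a threefold with rational singularities by replacing a divisor with divisors lying over curves. We combine the surface germs into a principal divisor and take the "polynomial part" of its equation (§3). This gives, locally, one function that generates $A$ up to normalization (§4). The minimal model program (§5) and deformations of Du Val singularities (§6) reduce the theorem to this situation.

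Several ingredients have precedents. Miyanishi [Mi2] and Bonnet [Bo] used topology to study quotients of $\mathbb A^3$. Section 5 follows the minimal model approach to open surfaces, as in [KeM]. The last step of §4 is in the spirit of Huneke's criterion [Hu], and §6 uses weighted versions of Néron's dilatations.

In §§2–6 we take $k=\mathbb C$. Homology is singular homology with rational coefficients. For singularities of pairs and the log minimal model program we follow [KM] and [Ko].

## 2. The quotient and its third homology

Let $X=\mathbb A^n$. Let $A\subset B$ be a *factorially closed* subalgebra: if $fg\in A\setminus\{0\}$ with $f,g\in B$, then $f,g\in A$. Put $K=\operatorname{Frac}A$. Then $A$ is a UFD with unit group $\mathbb C^*$, its primes remain prime in $B$, and $A=B\cap K$. Write $v_p$ for the valuation of $K$ given by a prime $p\in A$, and $\pi:X\to\operatorname{Spec}A$ for the natural map.

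A group $G$ as in Theorem A is connected and has no nontrivial characters. Hence $B^G$ is factorially closed, with fraction field $\mathbb C(X)^G$.

Call an open subscheme $Y\subset\operatorname{Spec}A$ *big* if it is a smooth variety and contains every prime ideal of height one.

**Lemma 2.1.** *Each $v_p$ is divisorial, and big open sets exist. If $Y$ is big, then $X\setminus\pi^{-1}(Y)$ has codimension at least two.*

*Proof.* The valuation $v_p$ is a nontrivial restriction of a divisorial valuation of $\mathbb C(X)$, so it is divisorial.

By [CI], $A$ lies in a finitely generated subalgebra of $K$. If $a\in A$ is a common denominator of its generators, then $A[1/a]$ is finitely generated. Given $p$, choose a normal finitely generated subalgebra $A_0\subset A$ containing $a$, such that $A_0[1/a]=A[1/a]$ and the centre of $v_p$ is a divisor. Choose $b\in A_0\setminus pA$ vanishing on the singular locus and on all components of $\{a=0\}$ other than that centre. Then $A[1/b]=A_0[1/b]$ is smooth. Finitely many sets $\operatorname{Spec}A[1/b]$ cover all primes of height one, and their union is big.

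Finally, if $P\in B$ is prime, then $PB\cap A$ is zero or equals $PA$ with $P\in A$. In both cases it is a point of $Y$. ∎

The *link* of an analytic cycle at a point is its intersection with a small sphere around that point, with multiplicities.

**Proposition 2.2.** *Let $A=B^G$, with $G$ as in Theorem A, and let $Y$ be big. Then $H_3(Y)$ is spanned by classes $(\pi\iota)_*[S^3]$, where $\iota:(\mathbb C^2,0)\to X$ is a holomorphic germ, $\pi\iota$ maps a punctured neighbourhood of $0$ into $Y$, and $S^3$ is a small sphere around $0$.*

*Proof.* By Rosenlicht's theorem there is a dense $G$-stable open subset of $X$ on which the fibres of $\pi$ are orbits. The divisors in its complement are $G$-stable, so they are defined by primes of $A$. Choose a squarefree $a\in A$, divisible by these primes, such that $Y_a=\operatorname{Spec}A[1/a]$ lies in $Y$. We may also arrange that $X_a=\pi^{-1}(Y_a)\to Y_a$ is smooth, is a topological fibre bundle [Ve], and has a finite étale multisection. By transfer, $H_3(X_a)\to H_3(Y_a)$ is surjective.

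We claim that $H_2(X_a)\to H_2(Y_a)$ is injective. A general fibre $F$ contains an orbit $G/G_x$ whose complement has codimension at least two. So $F$ and $G/G_x$ have the same $H^1$ and $H^2$. Since $H^1(G)=H^2(G)=0$, we have $H^1(G/G_x^\circ)=0$, and $H^2(G/G_x^\circ)$ is spanned by Chern classes of characters of $G_x^\circ$. Thus $H^1(F)=0$ and $H^2(F)$ is pure of weight two.

On the other hand, $W_2H^2(X_a)$ is the image of $H^2(X)=0$. By strictness of weights [De], $H^2(X_a)\to H^2(F)$ is zero. As $H_1(F)=0$, the sequence $H_2(F)\to H_2(X_a)\to H_2(Y_a)$ is exact, and the claim follows.

Remove the singular locus of $\{a=0\}$ from $Y$ to obtain $Y^\circ$. By general position, $H_3(Y^\circ)\to H_3(Y)$ is surjective. Remove the singular locus of $\{a=0\}$ from $\pi^{-1}(Y^\circ)$ to obtain $X^\circ$. Let $D_X\subset X^\circ$ and $D_Y\subset Y^\circ$ be the smooth divisors with equation $a=0$. Their Gysin sequences form a commutative diagram
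$$
\begin{array}{ccccccc}
H_3(X_a)&\to&H_3(X^\circ)&\to&H_1(D_X)&\to&H_2(X_a)\\
\downarrow&&\downarrow&&\downarrow&&\downarrow\\
H_3(Y_a)&\to&H_3(Y^\circ)&\to&H_1(D_Y)&\to&H_2(Y_a).
\end{array}
$$
Every component of $D_Y$ is dominated by a component of $D_X$, so the third vertical map is surjective. By the four lemma, so is the second.

The set $X\setminus X^\circ$ has codimension at least two, and $H_3(X)=0$. Hence $H_3(X^\circ)$ is spanned by small spheres in slices transverse to its components of codimension two. ∎

We also need the following standard fact.

**Lemma 2.3.** *Let $(V,y)$ be a rational threefold singularity, $\mathcal U$ a small conical Stein neighbourhood of $y$, and $\Theta$ a germ of analytic Weil divisor at $y$. The link of $\Theta$ vanishes in $H_3(\mathcal U\setminus y)$ if and only if a positive multiple of $\Theta$ is principal.*

*Proof.* Under the isomorphism $H_3(\mathcal U\setminus y)\cong H_4^{BM}(\mathcal U)$, the link corresponds to the Borel–Moore class of $\Theta$. This class vanishes for principal divisors.

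Conversely, suppose it vanishes. Take a resolution $\tilde{\mathcal U}\to\mathcal U$ that is an isomorphism over the smooth locus. By the localization sequence, the strict transform of $\Theta$ plus some rational combination of exceptional divisors has class zero in $H_4^{BM}(\tilde{\mathcal U})=H^2(\tilde{\mathcal U})$. Since $H^1(\tilde{\mathcal U},\mathcal O)=0$, the exponential sequence shows that a multiple of this divisor is principal. Push it forward to $\mathcal U$. ∎

## 3. A lemma on discs

Let $\kappa$ be a field of characteristic zero. Let $\mathbb K$ be an algebraic closure of $\kappa((\tau))$, with valuation $\operatorname{ord}$. Fix $m\ge1$ and elements $a_1,\dots,a_d\in\tau\kappa[\tau]$ that are distinct modulo $\tau^m$. Put
$$\mathcal D_\sigma=\{\alpha\in\mathbb K:\operatorname{ord}(\alpha-a_\sigma)\ge m\},\qquad \zeta_\sigma=(z-a_\sigma)/\tau^m .$$
Let $v_\sigma$ be the Gauss valuation of $\mathbb K(z)$ in the variable $\zeta_\sigma$. Thus
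$$v_\sigma(z-\alpha)=\min\{m,\operatorname{ord}(\alpha-a_\sigma)\}.$$
For $F\in\kappa[[\tau,z]]\subset\kappa[\zeta_\sigma][[\tau]]$, let $v_\sigma(F)$ be the order of $F$ in $\tau$. Call the corresponding coefficient in $\kappa[\zeta_\sigma]$ the *leading form* of $F$ at $\sigma$. We assume that
$$b=m+\sum_{\rho\ne\sigma}\operatorname{ord}(a_\sigma-a_\rho)\tag{3.1}$$
does not depend on $\sigma$.

**Lemma 3.1.** *Let $\ell\ge1$.*

1. *Suppose $F\in\kappa[[\tau,z]]$ and $v_\sigma(F)\ge\ell b$ for all $\sigma$. Then $z^{\ell d}$ divides $F(0,z)$. If $F(0,z)$ has order exactly $\ell d$, then $v_\sigma(F)=\ell b$ for all $\sigma$, and the degrees of the $d$ leading forms add up to $\ell d$.*

2. *Let $P_+,P_-\in\kappa[[\tau]][z]$ be monic, with all their roots in $\bigcup\mathcal D_\sigma$. Suppose that each disc contains exactly $\ell$ more roots of $P_+$ than of $P_-$. Let $Q$ be the quotient in the Euclidean division of $P_+$ by $P_-$. Then*
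$$P_+\equiv QP_-\pmod{\tau^{\ell b}},\qquad Q\equiv z^{\ell d}\pmod\tau,\qquad v_\sigma(Q)\ge\ell b\ \text{ for all }\sigma .$$

*Proof.* (1) Given $\alpha\in\mathbb K$, choose $\sigma$ maximizing $\operatorname{ord}(\alpha-a_\sigma)$. For $\rho\neq\sigma$ we have $\operatorname{ord}(\alpha-a_\rho)\le\operatorname{ord}(a_\sigma-a_\rho)$. Hence $\sum_\rho v_\rho(z-\alpha)\le b$, and equality forces $\alpha\in\mathcal D_\sigma$.

If $F(0,z)\ne0$, we may assume that $F$ is a Weierstrass polynomial. Summing over its roots gives
$$d\ell b\le\sum_\sigma v_\sigma(F)\le b\deg F.$$
If $\deg F=\ell d$, all these inequalities are equalities, so all roots lie in the discs. The degree of the leading form at $\sigma$ is the number of roots in $\mathcal D_\sigma$.

(2) By (3.1), $v_\sigma(P_+/P_-)=\ell b$ for every $\sigma$. Take the partial fraction decomposition
$$P_+/P_-=Q+\sum_\rho R_\rho,$$
where $R_\rho$ vanishes at infinity and has its poles in $\mathcal D_\rho$. As a function of $\zeta_\rho$, the term $R_\rho$ has a monic denominator with integral roots and a numerator of smaller degree. So if $R_\rho\neq0$, and $w$ is a valuation extending $\operatorname{ord}$ with $w(\zeta_\rho)<0$, then
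$$w(R_\rho)>v_\rho(R_\rho).\tag{3.2}$$
This applies to $w=v_\sigma$ for $\sigma\ne\rho$, and to the Gauss valuation in $z$.

Suppose $\mu=\min_\rho v_\rho(R_\rho)<\ell b$, with the minimum attained at $\sigma$. By (3.2), $v_\sigma(Q+R_\sigma)>\mu$. This is impossible: the leading form of $Q$ is a polynomial in $\zeta_\sigma$, while that of $R_\sigma$ is a nonzero rational function vanishing at infinity.

Therefore $v_\rho(R_\rho)\ge\ell b$ for all $\rho$. Now (3.2) gives the first and third assertions. The second holds because $P_\pm$ reduce to powers of $z$ modulo $\tau$. ∎

## 4. A criterion for finite generation

Let $A=B^G$ be as in Theorem A, of transcendence degree three. We treat two situations together.

- $A'=A$, $e=1$, and $\tau=\prod_i p_i$ is a product of pairwise non-associated primes of $A$.
- $A'=A[\tau]$, where $\tau^e=t$ and $t$ is a prime of $A$. Here there is one index $i$, and $p_i=\tau$.

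In both cases $A'$ is normal, and $\mu_e$ acts on it with invariant ring $A$. Each $p_i$ is prime in $A'$ and defines a divisorial valuation $v_i$. We have
$$A'=\{f\in A'[1/\tau]: v_i(f)\ge0\text{ for all }i\}.$$

**Proposition 4.1.** *Let $N\subset A'$ be a finitely generated $\mu_e$-stable subalgebra containing the $p_i$. Let $q\in A\cap(1+\tau N)$ satisfy $N[1/q\tau]=A'[1/q\tau]$. Put $V=\operatorname{Spec}N$ and $H=\operatorname{Spec}N/\tau N$. Assume:*

- *(a) $V$ has rational singularities along $H$; in particular it is normal and Cohen–Macaulay there.*
- *(b) The centre of each $v_i$ on $V$ is a curve $C_i$, and $H$ is smooth at the generic point of $C_i$.*
- *(c) Near each of its points, $C=\bigcup C_i$ equals $\{\tau=\phi_0=0\}$ as a set, for some $\phi_0\in N$.*

*Then $A'[1/q]$ and $A[1/q]$ are finitely generated.*

*Proof.* Being of finite type is a local property, and $A[1/q]=A'[1/q]^{\mu_e}$. So it suffices to find, for each closed point $y\in H$, an element $u\in N$ with $u(y)\ne0$ such that $A'[1/u]$ is finitely generated.

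If $y\notin C$, take $u\in qN$ vanishing on $C$ but not at $y$. Then $u\in\tau A'$, so $A'[1/u]=N[1/u\tau]$.

From now on, fix $y\in C$ and $\phi_0$ as in (c). Put $I=\{i:y\in C_i\}$. If $p_i(y)=0$, then $\{p_i=\phi_0=0\}$ contains a curve through $y$. This curve is some $C_j$, so $v_j(p_i)>0$ and $j=i$. Thus $p_i$ is a unit near $y$ for $i\notin I$.

### Step 1. The valuations are given by discs

Fix $i$. Choose $s,z\in N$ such that $s$ is nonconstant on $C_i$ and $\tau,z$ generate the maximal ideal of $\mathcal O_{V,C_i}$. Then $\hat{\mathcal O}_{V,C_i}=k_i[[\tau,z]]$, where $k_i\cong\mathbb C(C_i)$ is the coefficient field containing $\mathbb C(s)$.

Extend $k_i$ to a coefficient field of $\hat{\mathcal O}_{v_i}$, and expand $z=\sum_{j\ge1}\alpha_j\tau^j$ in that ring. The $\alpha_j$ generate the residue field of $v_i$ over $k_i$. That field has transcendence degree two over $\mathbb C$, so there is a first $\alpha_m$ transcendental over $k_i$. Put
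$$k_i'=k_i(\alpha_1,\dots,\alpha_{m-1}),\qquad d_i=[k_i':k_i],\qquad a=\sum_{j<m}\alpha_j\tau^j .$$
Then $v_i$ is the order in $\tau$ after the substitution
$$k_i[[\tau,z]]\to k_i'[\zeta][[\tau]],\qquad z\mapsto a+\tau^m\zeta,\tag{4.1}$$
and its residue field is $k_i'(\zeta)$.

Let $C_i'$ be the normalization of $C_i$ in $k_i'$, and let $\nu:C'=\bigsqcup C_i'\to C$ be the natural map. All but finitely many points $c\in C_i$ have the following properties; call such points *good*.

- The functions $s-s(c),\tau,z$ are holomorphic coordinates on $V$ at $c$, and $C=\{\tau=z=0\}$ there.
- The fibre $\nu^{-1}(c)$ consists of $d_i$ points $\sigma$, at each of which $a$ defines a holomorphic germ $a_\sigma(s,\tau)$.

At a good point we are in the setting of §3, with $\kappa=\mathbb C((s-s(c)))$. The $a_\sigma$ are the conjugates of $a$ over $k_i$. So the number (3.1) depends on neither $\sigma$ nor $c$; call it $b_i$.

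### Step 2. A three-dimensional homology class

Choose a big open set $Y$. Let $Y'$ be its preimage in $\operatorname{Spec}A'$, and let $\psi:Y'\to V$ be the natural map. We may enlarge $Y$ so that $Y'$ contains the smooth locus of $\operatorname{Spec}N[1/q\tau]$. After removing a subset of $\{\tau=0\}$ of codimension at least two in $Y'$, we may also assume that $E=\{\tau=0\}\subset Y'$ is smooth and that $y\notin\psi(Y')$.

Then $Y'$ is smooth and $Y'/\mu_e=Y$. The group $\mu_e$ fixes $E$ pointwise, and hence fixes $C$ pointwise. Since $E$ is normal, $\psi|_E$ factors through a morphism $\eta:E\to C'$. By Step 1, $\eta$ has a rational section over each $C_i'$.

Consider the two maps
$$\psi_*:H_3(Y')\to H_3(V\setminus y),\qquad
\operatorname{wt}:H_3(Y')\xrightarrow{\ \cdot E\ }H_1(E)\xrightarrow{\ \eta_*\ }H_1\big(C'\setminus\nu^{-1}(y)\big).$$
Let $\mathcal U$ be a small conical neighbourhood of $y$. For $\xi\in\nu^{-1}(y)$, let $\lambda_\xi$ be a small loop around $\xi$. Since $V$ and $C'$ are affine, $H_4(V)=0$ and $H_2(C')=0$ [Ha]. Consequently:

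$(*)$ *The map $H_3(\mathcal U\setminus y)\to H_3(V\setminus y)$ is injective, and the classes $\lambda_\xi$ are linearly independent.*

Replace $\phi_0$ by a power, so that for each $i\in I$ the order of $\phi_0|_H$ along $C_i$ is $\ell_id_i$, with $\ell_i$ a positive integer. Put $\ell_\xi=\ell_i$ for $\xi\in C_i'$.

**Claim.** There is a $\mu_e$-invariant class $\gamma\in H_3(Y')$ with
$$\psi_*\gamma=0,\qquad \operatorname{wt}(\gamma)=\sum_\xi\ell_\xi\lambda_\xi .\tag{4.2}$$

To prove this, put $\Omega=\mathcal U\setminus(\operatorname{Sing}V\cup\operatorname{Sing}H\cup\{y\})$ and $\Omega'=\psi^{-1}(\Omega)$. The map $\psi$ identifies $\Omega'\setminus E$ with $\Omega\setminus H$. The smooth divisors $E\cap\Omega'$ and $H\cap\Omega$ both have equation $\tau=0$. So the Gysin sequences form a commutative diagram
$$
\begin{array}{ccccccc}
H_3(\Omega\setminus H)&\to&H_3(\Omega')&\to&H_1(E\cap\Omega')&\to&H_2(\Omega\setminus H)\\
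\|&&\downarrow&&\downarrow&&\|\\
H_3(\Omega\setminus H)&\to&H_3(\Omega)&\to&H_1(H\cap\Omega)&\to&H_2(\Omega\setminus H).
\end{array}
$$

Add a general constant multiple of $\tau$ to $\phi_0$. Then, near $y$, the divisor of $\phi_0$ lies in $\Omega\cup\{y\}$. Let $\gamma_0\in H_3(\Omega)$ be its link. The image of $\gamma_0$ in $H_1(H\cap\Omega)$ is the link of $\sum\ell_id_iC_i$.

Use the rational sections of $\eta$ to lift $\sum\ell_\xi\lambda_\xi$ to a class $\delta\in H_1(E\cap\Omega')$. Since $C_i'\to C_i$ has degree $d_i$, the classes $\delta$ and $\gamma_0$ have the same image in $H_1(H\cap\Omega)$. A diagram chase gives a class in $H_3(\Omega')$ that maps to both $\delta$ and $\gamma_0$. It satisfies (4.2), because $\gamma_0$ is the link of a principal divisor. Averaging its image in $H_3(Y')$ over $\mu_e$ preserves (4.2). This proves the claim.

### Step 3. A meromorphic function

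We have $H_3(Y')^{\mu_e}\cong H_3(Y)$. Pull back the germs of Proposition 2.2 along the finite flat map $\operatorname{Spec}A'\to\operatorname{Spec}A$. We obtain
$$\gamma=\sum_j r_j[T_j],\qquad r_j\in\mathbb Q .$$
Here each $T_j$ is a Cohen–Macaulay surface germ with a holomorphic map to $V$. Away from the base point this map lifts to $Y'$, and $[T_j]$ is the image of the link of $T_j$.

If the base point of $T_j$ does not map to $y$, then $\psi_*$ and $\operatorname{wt}$ both kill $[T_j]$. Indeed, the two images are supported in a contractible subset of $V\setminus y$ and in a disjoint union of discs in $C'\setminus\nu^{-1}(y)$. We discard these terms, which does not affect (4.2).

Let $T$ be one of the remaining germs. Since $y\notin\psi(Y')$, the map $T\to(V,y)$ is finite. Let $\bar T$ be the push-forward divisor. Its support meets $H$ only inside $C$. Moreover,
$$\operatorname{wt}[T]=\sum_\xi w_\xi(T)\lambda_\xi,$$
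where $w_\xi(T)$ is the degree over the germ $(C',\xi)$ of the curve $\{\tau=0\}\subset T$, counted with multiplicities.

We describe $\bar T$ at a good point $c\in C_i\setminus\{y\}$ close to $y$. Let $\sigma\in\nu^{-1}(c)$. Near any point of $\eta^{-1}(\sigma)$ in $Y'$ we have
$$z=a_\sigma(s,\tau)+\tau^m\cdot(\text{a holomorphic function}).\tag{4.3}$$
Indeed, the coefficients of $a_\sigma$ are algebraic over $\mathbb C(s)$ and restrict to the $\alpha_j$ on $E$. By uniqueness in Hensel's lemma, they equal the $\alpha_j$ in the completion along $E$.

At a point of $T$ over $c$, the local ring of $T$ is finite and free over $\mathbb C\{s-s(c),\tau\}$. A local equation of $\bar T$ at $c$ is the product of the characteristic polynomials of $z$ on these local rings. By (4.3), the points lying over $\sigma$ contribute roots in $\mathcal D_\sigma$. If $\sigma$ is close to $\xi$, they contribute exactly $w_\xi(T)$ roots.

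By (4.2) and $(*)$, the divisor $\Theta=\sum r_j\bar T_j$ has zero link in $H_3(\mathcal U\setminus y)$, and $\sum_jr_jw_\xi(T_j)=\ell_\xi$ for every $\xi$. Multiply all $r_j$ and $\ell_i$ by a suitable positive integer. By Lemma 2.3, we may then assume that the $r_j$ are integers and that $\Theta=\operatorname{div}\Psi$ for a meromorphic function $\Psi$ near $y$. It has two properties.

1. $\Psi$ is a holomorphic unit at the points of $H\setminus C$ near $y$.
2. At each $c\in C_i\setminus\{y\}$ near $y$, we have $\Psi=\varepsilon P_+/P_-$. Here $\varepsilon$ is a unit, and $P_\pm\in\mathbb C\{s-s(c),\tau\}[z]$ satisfy the hypotheses of Lemma 3.1(2) with $\ell=\ell_i$.

### Step 4. The polynomial part of $\Psi$

Put
$$g=\prod_{i\in I}p_i^{\ell_ib_i},\qquad J=\{F\in N: v_i(F)\ge\ell_ib_i\text{ for all }i\in I\}.$$
The associated points of $N/J$ are the generic points of the $C_i$ with $i\in I$. At a good point of such a $C_i$ we have
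$$J\,\kappa[[\tau,z]]=\{F:v_\sigma(F)\ge\ell_ib_i\text{ for all }\sigma\}.\tag{4.4}$$
To see this, note that $J\,k_i[[\tau,z]]$ has finite codimension and is the kernel of (4.1) modulo $\tau^{\ell_ib_i}$. Then tensor with $\kappa$, using $k_i'\otimes_{k_i}\kappa=\kappa^{d_i}$.

Let $\mathcal O$ denote the analytic structure sheaf of $V$ near $y$. By property 1, $\Psi$ defines a section of $\mathcal O/g\mathcal O$ on $H\setminus C$. Near a point $c\in C\setminus\{y\}$, Lemma 3.1(2) shows that this section agrees with the holomorphic function $\varepsilon Q$.

The sheaf $\mathcal O/g\mathcal O$ is Cohen–Macaulay of dimension two. So these local extensions are unique and glue, and the resulting section extends across $y$. Lift it to $\phi\in\mathcal O_y$.

Near $c$ we have $\phi\equiv\varepsilon Q\pmod g$. By Lemma 3.1(2), (4.4) and faithful flatness, the class of $\phi$ in $\mathcal O/J\mathcal O$ vanishes generically on every branch of $C$. This sheaf has no embedded points, so $\phi\in J\mathcal O_y$. Also, $\phi|_H$ is invertible off $C$ and has order exactly $\ell_id_i$ along each branch of $C_i$.

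Now let $F\in J$. By Lemma 3.1(1), the quotient $F|_H/\phi|_H$ is holomorphic on $H\setminus\{y\}$ near $y$. It is therefore holomorphic at $y$, since $H$ has depth two. As $\phi\in J\mathcal O_y$, this quotient is a unit for some $F\in J$. We have found an *algebraic* function $F\in J$ such that
$$\{\tau=F=0\}=C\ \text{ near }y,\qquad \operatorname{ord}_{C_i}(F|_H)=\ell_id_i\quad(i\in I).$$

### Step 5. Conclusion

Choose $u\in N$ with $u(y)\ne0$, divisible by $q$ and by the $p_i$ with $i\notin I$, such that $\{\tau=F=0\}=C$ on $\operatorname{Spec}N[1/u]$. Put $f=F/g\in A'$. Since $g,F$ is a regular sequence in $N[1/u]$,
$$N[1/u][f]\cong N[1/u][Z]/(gZ-F).$$
Modulo $\tau$, this ring is $\big(N[1/u]/(\tau,F)\big)[Z]$. So the divisor of $\tau$ has components $C_i\times\mathbb A^1$ for $i\in I$, with multiplicities $\ell_id_i$. By [Fu, Example 1.2.3],
$$\ell_id_i=\sum_w w(\tau)\,[\mathbb C(w):k_i(Z)].\tag{4.5}$$
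Here $w$ runs over the prime divisors of the normalization that lie over $C_i\times\mathbb A^1$, and $\mathbb C(w)$ is the residue field.

By Lemma 3.1(1), $v_i(f)=0$, and the residue of $f$ is a polynomial in $k_i'[\zeta]$ whose $d_i$ conjugates have total degree $\ell_id_i$. Its degree is therefore $\ell_i$. So $v_i$ occurs in (4.5) and contributes $\ell_id_i$, which makes it the only term.

Hence the normalization of $N[1/u][f]$ is
$$\{x\in N[1/u\tau]:v_i(x)\ge0\text{ for }i\in I\}=A'[1/u].$$
This ring is therefore finitely generated. ∎

## 5. Applying the minimal model program

Let $A\subset B$ be factorially closed, of transcendence degree two or three.

A *log model* of $A$ is a projective $\mathbb Q$-factorial dlt pair $(W,\Delta)$, with $\Delta$ reduced and $\mathbb C(W)=K$, such that every prime divisor not in $\Delta$ defines one of the valuations $v_p$. A *negative fibration* is a log model together with a contraction $W\to S$, with $\dim S<\dim W$, such that $K_W+\Delta$ is not pseudo-effective over $S$.

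**Lemma 5.1.** *There is a negative fibration with $S$ a point.*

*Proof.* Let $(W,\Delta)$ be a log smooth compactification of a big open set $Y$. By Lemma 2.1, a general line in $X$ maps into $Y$. A suitable family of lines therefore gives a dominant generically finite morphism $\beta:\mathbb P^1\times\Sigma\to W$, with $\Sigma$ smooth and $\beta^{-1}(\Delta)\subset\{\infty\}\times\Sigma$.

By the logarithmic ramification formula, $\beta^*(K_W+\Delta)$ has degree at most $-1$ on a general $\mathbb P^1$. These curves sweep out a dense subset of $W$, so $K_W+\Delta$ is not pseudo-effective. ∎

Fix a negative fibration of the smallest possible relative dimension $r$, and put $L=\mathbb C(S)$. We may add vertical divisors to $\Delta$, pass to a log resolution with all exceptional divisors in the boundary, and run the log minimal model program over $S$. The result is a log model with a $(K_W+\Delta)$-Mori fibre structure. By minimality of $r$, its base still has function field $L$. From now on $W\to S$ denotes any Mori fibre space obtained in this way.

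We use the following construction twice. Let $D_1\ne D_2$ be components of $\Delta$, and let $m_1D_1$ and $m_2D_2$ be positive Cartier multiples. Let $\mu:W'\to W$ be the normalized blow-up of $\mathcal O(-m_1D_1)+\mathcal O(-m_2D_2)$. Its fibres have dimension at most one, so every exceptional divisor dominates a component of $D_1\cap D_2$. The pair has simple normal crossings at the generic point of such a component [Ko, Theorem 4.16]. Hence there is exactly one exceptional divisor over each component, it is toroidal, and
$$K_{W'}+\Delta'=\mu^*(K_W+\Delta),\qquad \Delta'=\mu^{-1}(\Delta)_{\rm red}.\tag{5.1}$$

**Lemma 5.2.** *The boundary $\Delta$ has exactly one horizontal component $D$. The ring $R=A\cap L$ is factorially closed in $B$, is finitely generated, and has fraction field $L$. For some nonzero $h\in R$, the scheme $\operatorname{Spec}R[1/h]$ is an open subset of $S$, and its preimage in $W\setminus D$ is $\operatorname{Spec}A[1/h]$.*

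*Proof.* Elements of $A$ are regular on $W\setminus\Delta$. If $\Delta$ had no horizontal component, we would get $A\subset L$, which is false. If $r=1$, there is only one, because $K_W+\Delta$ has negative degree on the generic fibre.

Let $r\ge2$, and suppose that $D_1\ne D_2$ are horizontal components. The relative Picard number is one. So, over a dense open subset $S^\circ\subset S$, we have $m_1D_1-m_2D_2=\operatorname{div}(x)$ for some $x\in K$ and positive Cartier multiples $m_jD_j$. On the blow-up above, $x$ defines a morphism $W'|_{S^\circ}\to S^\circ\times\mathbb P^1$. Its fibres map finitely into fibres of $W\to S$. By (5.1), $K_{W'}+\Delta'$ is anti-ample on them. A log resolution and Stein factorization now give a negative fibration of relative dimension $r-1$, a contradiction.

Let $W_L$ be the generic fibre. As $D_L$ is irreducible, the unit group of $W_L\setminus D_L$ is $L^*$. If a prime $p\in A$ occurs as a divisor on $W_L\setminus D_L$, then $v_p$ is trivial on $L$. Otherwise $p$ is a unit there, so $p\in L$. Thus $L^*$ is generated by $\mathbb C^*$ and the primes of the second kind. It follows that $R$ is factorially closed and has fraction field $L$. It is finitely generated by Zariski's theorem.

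Finally, choose $h$ so that $\operatorname{Spec}R[1/h]$ is open in $S$ and $\Delta=D$ over it. Its preimage in $W\setminus D$ is affine, since $D$ is relatively ample. Only finitely many primes of $A$ fail to occur as divisors on this preimage, and they lie in $R$. Multiply $h$ by them. ∎

Two cases follow at once.

- **If $r=\dim W$,** then $\operatorname{Spec}A=W\setminus D$. So $A$ is finitely generated and has klt singularities.
- **If $r=1$,** then $W_L\setminus D_L\cong\mathbb A^1_L$. After enlarging $h$, we have
$$A[1/h]=R[1/h][z]\quad\text{for some }z\in A.\tag{5.2}$$

In particular we recover the following fact; compare [Mi2].

**Lemma 5.3.** *A factorially closed subalgebra of $B$ of transcendence degree two has rational singularities.*

*Proof.* It is finitely generated by Zariski's theorem. If $r=2$, it is klt. If $r=1$, its spectrum is a factorial affine surface with constant units that contains a cylinder. Such a surface is $\mathbb A^2$ [Mi1]. ∎

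## 6. Relative dimension two

Let $A=B^G$ be as in Theorem A, of transcendence degree three, and suppose $r=2$. Then $R$ is a one-dimensional affine UFD with constant units, so $R=\mathbb C[t]$. Every $t-c$ with $c\in\mathbb C$ is prime in $A$.

**Proposition 6.1.** *In this case $A$ is finitely generated.*

It suffices to find, for each $c\in\mathbb C$, a polynomial $q\in\mathbb C[t]$ with $q(c)=1$ such that $A[1/q]$ is finitely generated. We may take $c=0$.

Choose the Mori fibre space $W\to\mathbb P^1$ so that $\Delta$ contains the reduced fibre $F$ over $0$. This fibre is irreducible, because the relative Picard number is one. Choose $q$ with $q(0)=1$ such that, over $S^\circ=\operatorname{Spec}\mathbb C[t,1/q]$,
$$\Delta=D+F,\qquad W\setminus\Delta=\operatorname{Spec}A[1/qt].$$
From now on we restrict $W$ to $S^\circ$.

For $e\ge1$, put $A_e=A[1/q][\tau]$ with $\tau^e=t$. Let $v$ be its $\tau$-adic valuation. A *Du Val model* consists of an integer $e$ and a finitely generated $\mu_e$-stable $\mathbb C[\tau,1/q]$-subalgebra $N\subset A_e$ such that:

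- $N[1/\tau]=A_e[1/\tau]$;
- $H=\operatorname{Spec}N/\tau N$ is an integral normal surface with at most Du Val singularities.

Such an $N$ is normal. Adjoining a root of $\tau$ gives another Du Val model with the same $H$.

**Lemma 6.2.** *A Du Val model exists.*

*Proof.* The curve $D\cap F$ is connected, since it supports an ample divisor on $F$. Its components are the minimal log canonical centres of $(W,D+F)$, so they are disjoint. Hence $D\cap F$ is irreducible.

Choose $m$ such that $mD$ is Cartier and very ample over $S^\circ$. Let $f_1,\dots,f_l\in A[1/qt]$ generate the module $H^0(W,mD)$. Choose $M\ge1$ such that every $t^Mf_j$ lies in $A[1/q]$.

Let $\mu:W'\to W$ be the normalized blow-up of $\mathcal O(-mD)+(t^M)$. It has one exceptional divisor $H_0$. Let $D'$ and $F'$ be the strict transforms of $D$ and $F$. The map $(1:t^Mf_1:\dots:t^Mf_l)$ is a morphism on $W'$, and the preimage of the affine chart is $U=W'\setminus D'$. Thus $U$ is proper and birational over $V_0=\operatorname{Spec}N_0$, where $N_0$ is the normalization of $\mathbb C[t,1/q,t^Mf_1,\dots,t^Mf_l]$.

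We have $N_0\subset A[1/q]$ and $N_0[1/t]=A[1/qt]$. The divisor $F'$ is contracted to a point. So the fibre of $V_0$ over $0$ is the image of $H_0$, which we also call $H_0$.

We claim that $(V_0,H_0)$ is plt. Write $K_W+\Delta\sim_{\mathbb Q}-\alpha D$ with $\alpha>0$. On $U$ we have $\mu^*(mD)=jH_0$ and $\operatorname{div}(t^M)=jH_0+j'F'$, with $j,j'>0$. By (5.1),
$$K_U+H_0+(1-\epsilon)F'\sim_{\mathbb Q}0,\qquad \epsilon=\alpha j'/m>0 .$$
So this divisor is the pull-back of $K_{V_0}+H_0$. The log discrepancy of a divisorial valuation $w$ for $(V_0,H_0)$ therefore equals its log discrepancy for $(W,\Delta)$ plus $\epsilon\, w(F')$. The log canonical places of $(W,\Delta)$ are the monomial valuations in $D$ and $F$. The only one centred on $U\setminus F'$ is $H_0$. This proves the claim.

Let $e$ be the order of $t$ along $H_0$. Let $N\subset A_e$ be the integral closure of $N_0$ in $K(\tau)$, and put $V=\operatorname{Spec}N$. The cover $V\to V_0$ is étale in codimension one, and $H=\operatorname{div}\tau$ is the reduced preimage of $H_0$. Hence $(V,H)$ is plt, and $H$ is normal and klt [KM, 5.20, 5.50, 5.51].

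Since $A[1/qt]$ is a UFD, $K_{V_0}$ is linearly equivalent to an integer multiple of $H_0$. Thus $K_V\sim0$. So $H$ is Gorenstein, and its singularities are Du Val. Finally, $\mu_e$ permutes the connected components of $H$ transitively and fixes the centre of $v$. Hence $H$ is connected. ∎

**Lemma 6.3.** *There is a Du Val model on which the centre of $v$ has positive dimension.*

*Proof.* We use the following facts about a Du Val singularity $f(x_1,x_2,x_3)=0$, where $f$ is weighted homogeneous of degree $\delta$ for positive weights $w_i$; see [Sl].

- If $M_1,M_2,\dots$ is a monomial basis of the Jacobian algebra, then each $M_j$ has weighted degree $\delta_j<\delta$.
- For $(c_j)\ne0$, the surface $f+\sum c_jM_j=0$ is integral and normal. Its singularities are Du Val, with Milnor numbers smaller than that of $f$.

Suppose the centre of $v$ on a Du Val model $N$ is a closed point $y$. It is fixed by $\mu_e$. Let $\hat N$ be the completed local ring at $y$, with its natural map to $\hat{\mathcal O}_v$. The residue field of $v$ is not $\mathbb C$, so
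$$\text{the image of }\hat N\text{ in }\hat{\mathcal O}_v\text{ is not contained in }\mathbb C[[\tau]].\tag{6.1}$$

*Suppose first that $y$ is singular on $H$.* Write $(H,y)$ as a quotient of $(\mathbb C^2,0)$. The action of $\mu_e$ lifts to the action of a finite group on $(\mathbb C^2,0)$, which can be linearized. So $(H,y)$ has a weighted homogeneous equation $f=0$ in coordinates $x_i$ that are eigenvectors for $\mu_e$.

Lifting the coordinates and the equation to eigenvectors, we can arrange that
$$\hat N=\mathbb C[[\tau,x_1,x_2,x_3]]\Big/\Big(f+\sum_j\beta_j(\tau)M_j\Big),\qquad \beta_j(0)=0 .$$
Indeed, an unwanted term $\tau^l\sum g_i\,\partial f/\partial x_i$ is removed, modulo $\tau^{l+1}$, by the substitution $x_i\mapsto x_i-\tau^lg_i$. Projecting to eigenspaces makes each substitution equivariant.

Put
$$\lambda=\min_{i,j}\Big\{\frac{v(x_i)}{w_i},\ \frac{\operatorname{ord}\beta_j}{\delta-\delta_j}\Big\}.$$
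This number is positive, and it is finite by (6.1). After adjoining a root of $\tau$, we may assume that it is an integer.

Give $\tau$ weight $1$ and $x_i$ weight $\lambda w_i$, and put $\rho=\max_i\lambda w_i$. The monomials of weight at least $\rho$ generate a $\mu_e$-stable ideal of finite colength in $\hat N$. It comes from an ideal $\mathfrak a\subset N$ supported at $y$. Since $v(\mathfrak a)\ge\rho$, the algebra $N'=N[\mathfrak a/\tau^\rho]$ lies in $A_e$.

The fibre $\{\tau=0\}$ of $N'$ lies over $y$, so it can be computed over $\hat N$. With $x_i'=x_i/\tau^{\lambda w_i}$, we have $N'\otimes_N\hat N=\hat N[x_1',x_2',x_3']$. Hence
$$N'/\tau N'=\mathbb C[x_1',x_2',x_3']\Big/\Big(f(x')+\sum c_jM_j(x')\Big),$$
where $c_j$ is the coefficient of $\tau^{\lambda(\delta-\delta_j)}$ in $\beta_j$. So $N'$ is a Du Val model.

If some $c_j\ne0$, all singular points of the new fibre have smaller Milnor number. If all $c_j=0$, then $v(x_i')=0$ for some $i$. In that case the centre of $v$ is not the origin, which is the only singular point. After finitely many steps, the centre is therefore a smooth point of $H$ or has positive dimension.

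*Suppose now that $y$ is smooth on $H$,* so that $\hat N=\mathbb C[[\tau,x_1,x_2]]$. Replace $N$ by $N[\mathfrak m_y/\tau]$. This is a Du Val model whose fibre is $\mathbb A^2$, with coordinates $x_1/\tau$ and $x_2/\tau$. If this step could be repeated forever, the images of $x_1,x_2$ in $\hat{\mathcal O}_v$ would lie in $\mathbb C[[\tau]]$, contradicting (6.1). ∎

*Proof of Proposition 6.1.* Take $N$ as in Lemma 6.3. If the centre of $v$ is $H$, then $N=A_e$, and $A[1/q]=N^{\mu_e}$ is finitely generated.

Otherwise the centre is a curve $C\subset H$. Clearing powers of $q$, write $N=N_1[1/q]$, where $N_1\subset A[\tau]$ is finitely generated, is $\mu_e$-stable, and contains $\tau$. We check the hypotheses of Proposition 4.1 for $N_1$.

Condition (a) holds by Elkik's theorem [El], because the Cartier divisor $H$ has rational singularities. Condition (b) holds because $H$ is normal. Condition (c) holds because every curve on a surface with Du Val singularities is $\mathbb Q$-Cartier. Hence $A[1/q]$ is finitely generated. ∎

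## 7. Proofs of the main results

An algebraic action is defined over a finitely generated field. Taking invariants commutes with field extension, and finite generation is unaffected by it. So we may assume $k=\mathbb C$.

**Proof of Theorem A.** Put $A=B^G$. By Zariski's theorem we may assume that $\operatorname{trdeg}A=3$. Let $r$ be as in §5. The case $r=3$ was settled after Lemma 5.2, and the case $r=2$ is Proposition 6.1.

Let $r=1$, and take $h$ and $z$ as in (5.2). If $h$ is constant, then $A=R[z]$. Otherwise we may assume that $h=\prod p_i$ is squarefree. Replacing $z$ by $hz$, we may also assume that $z\in hA$.

Apply Proposition 4.1 with $e=1$, $\tau=h$, $q=1$ and $N=R[z]$. By Lemma 5.3, $V=\operatorname{Spec}R\times\mathbb A^1$ has rational singularities. Since $p_iA\cap R=p_iR$, the centre of $v_{p_i}$ is the curve $\{p_i=z=0\}$. The surface $H=\operatorname{Spec}(R/hR)\times\mathbb A^1$ is smooth at the generic point of this curve. Condition (c) holds with $\phi_0=z$. Therefore $A$ is finitely generated. ∎

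**Proof of Theorem B.** Let $G$ act on $\mathbb A^4$, and let $U$ be its unipotent radical. Either $U$ acts trivially, or its general orbit has positive dimension and $\operatorname{trdeg}B^U\le3$. In both cases $B^U$ is finitely generated, by Theorem A in the second. Since $G/U$ is reductive, $B^G=(B^U)^{G/U}$ is finitely generated. The statement about derivations is the case $G=\mathbb G_a$. ∎

**Proof of Corollary C.** Replace $G$ by its Zariski closure. As above, it suffices to treat its unipotent radical $U$, which we may assume is nontrivial. If $\operatorname{trdeg}B^U\le3$, apply Theorem A.

Otherwise $\operatorname{trdeg}B^U=4$. Choose a subgroup $\mathbb G_a\subset U$. Then $B^{\mathbb G_a}$ is algebraic over $B^U$. Since $U$ is connected, $B^U$ is algebraically closed in $B$, so the two rings are equal. Weitzenböck's theorem completes the proof. ∎
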